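\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem*{theoremA}{Theorem A}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathcal P}
\newcommand{\EE}{\mathcal E}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}

\begin{document}

\title[Long curves under the spectral gap condition]{On the probability that a stationary Gaussian field with spectral gap stays above a level along a long curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a smooth centered isotropic Gaussian field on $\R^2$ with unit variance whose spectral measure vanishes on the disk of radius $\delta$. For every $\ell>0$, the probability that $f\ge\ell$ along some curve crossing a large square of side $L$ is at most $e^{-c\ell^2\sqrt{\delta L}}$, and the order $\sqrt L$ is attained. For the random plane wave this probability is at least $e^{-CL^{3/4}\log L}$. Thus its subcritical crossing probabilities do not decay exponentially, which answers a question of Muirhead, Rivera and Vanneuville.
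\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a centered continuous stationary Gaussian field on $\R^2$ with unit variance. For a level $\ell$ and a length $L$, put
$$
P_\ell(L)=\PP\{f\ge\ell\text{ on some curve crossing }[0,L]^2\text{ from left to right}\}\,.
$$
We ask what a gap in the spectrum of $f$ says about this probability. On the line the only curves are intervals, and Feldheim, Feldheim, Jaye, Nazarov and Nitzan \cite{FFJNN} proved that a gap of size $\delta$ alone forces the bound $e^{-c\delta^2L^2}$, already at level $0$. In the plane the field can choose its curve. For smooth isotropic fields with a gap, $P_0(L)=\frac12$ by symmetry, so the question concerns $\ell>0$.

The most studied such field is the \emph{random plane wave}, whose spectral measure is uniform on the unit circle. Its excursion sets are expected to resemble Bernoulli percolation \cite{BS}. Muirhead, Rivera and Vanneuville \cite{MRV} proved that it satisfies $P_\ell(L)\le Ce^{-c\sqrt{\log L}}$ for every $\ell>0$. They suspected that the decay is in fact exponential, and asked whether this is so and for which fields exponential decay holds \cite[Question 1.14]{MRV}. Our first result is the planar counterpart of the theorem of \cite{FFJNN}.

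\begin{theorem}\label{upper}
Let $f$ be isotropic and almost surely of class $C^3$, and suppose that its spectral measure $\mu$ satisfies
$$
\mu(\{|\xi|<\delta\})=0\quad\text{for some }\delta>0\,.
$$
Then for every $\ell>0$ and all $L\ge L_0(f,\ell)$,
\begin{equation}\label{main}
P_\ell(L)\le e^{-c\ell^2\sqrt{\delta L}}\,,
\end{equation}
where $c>0$ is an absolute constant.
\end{theorem}

The square root is sharp: Section \ref{sharpness} exhibits a field of this kind with $P_\ell(L)\ge e^{-C(\ell)\sqrt L}$ for every $\ell$. Isotropy cannot be dropped, as fields depending only on the second coordinate show. Our second result says that exponential decay fails for the random plane wave itself.

\begin{theorem}\label{rpw}
Let $f$ be the random plane wave and let $\ell\ge0$. For all large $L$ there is a non-random polygonal line $\gamma$ crossing $[0,L]^2$ from left to right such that
$$
\PP\{f\ge\ell\text{ on }\gamma\}\ge e^{-CL^{3/4}\log L}\,.
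$$
Consequently, $e^{-CL^{3/4}\log L}\le P_\ell(L)\le e^{-c\ell^2\sqrt L}$ for $\ell>0$ and large $L$.
\end{theorem}

The line $\gamma$ has to be crooked. The restriction of the random plane wave to a straight line has spectral density $\frac1\pi(1-t^2)^{-1/2}$, so by \cite{FFN} it stays positive on a segment of length $L$ only with exponentially small probability. We do not determine the exact exponent for the random plane wave between $\frac12$ and $\frac34$.

The proofs also show that, for oscillating covariances of Bessel type, the borderline for exponential decay is $|x|^{-1}$ (Remarks \ref{general} and \ref{threshold}). This is the same borderline as for positive covariances. Another consequence is that the longest excursion of the random plane wave above $\ell$ in a square of side $R$ is much longer than the $\log R$ of subcritical Bernoulli percolation (Corollary \ref{largest}).

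Subexponential decay was previously known for the Gaussian free field on $\Z^3$ \cite{GRS} and for a class of fields with regularly varying covariance \cite{MS}. There it is caused by a spectral singularity at the origin, and the straight segment is an optimal curve. The link between paths and capacity appears in \cite{AMS}; see \cite{FFM} for persistence on balls under such a singularity. The decoupling inequality of \cite{M} does apply to the random plane wave, but its error term has the size of the covariance, and we know of no earlier superpolynomial upper bound for this field.

\section{Basic facts about stationary Gaussian fields}

We write the covariance as
$$
k(x)=\EE[f(0)f(x)]=\int_{\R^2}e^{ix\cdot\xi}\,d\mu(\xi)\,,\qquad k(0)=1\,.
$$
The field is \emph{isotropic} if $\mu$ is rotation invariant. In that case we denote by $m$ the distribution of $|\xi|$ under $\mu$, so that $k(x)=\int J_0(\lambda|x|)\,dm(\lambda)$. Since $|J_0(r)|\le r^{-1/2}$, the gap condition of Theorem \ref{upper} gives
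\begin{equation}\label{decay}
|k(x)|\le(\delta|x|)^{-1/2}\,.
\end{equation}

A \emph{curve} is a continuous path, and its \emph{size} is the larger of the lengths of its two coordinate projections. Put $Q(z,r)=z+[-r,r]^2$, and let $\Gamma(z,l)$ be the family of curves of size at least $l$ lying in $Q(z,2l)$. Every curve of size at least $l$ contains an arc of size exactly $l$. Such an arc belongs to $\Gamma(z,l)$, where $z$ is the point of $l\Z^2$ nearest to its starting point. We take the probability space to be complete, so that all events below are measurable.

We use planar duality in the following form. If $g$ is continuous on a rectangle and $t<t'$, then either $g\ge t$ on a curve crossing the rectangle from left to right, or $g\le t'$ on a curve crossing it from top to bottom. This is the Hex lemma applied to a fine triangulation.

Let $H$ be the Cameron--Martin space of $f$. For $G\in L^2(\mu)$, the function $h(x)=\re\int e^{ix\cdot\xi}G(\xi)\,d\mu(\xi)$ belongs to $H$ and $\|h\|_H\le\|G\|_{L^2(\mu)}$. For every $h\in H$ and every finitely supported signed measure $\nu$,
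\begin{equation}\label{dual}
\Bigl(\int h\,d\nu\Bigr)^2\le\|h\|_H^2\;\EE\Bigl[\Bigl(\int f\,d\nu\Bigr)^2\Bigr]\,.
\end{equation}
The density of the law of $f+h$ with respect to the law of $f$ has second moment $e^{\|h\|_H^2}$. By the Cauchy--Schwarz inequality, every event $E$ therefore satisfies
\begin{equation}\label{shift}
\PP\{f\in E\}\ge e^{-\|h\|_H^2}\,\PP\{f+h\in E\}^2\,.
\end{equation}

Let $X$ be a continuous functional on the space of continuous functions on a square, and suppose that $|X(g+h)-X(g)|\le\sqrt V\|h\|_H$ for all $g$ and all $h\in H$. The Gaussian concentration inequalities state that, for $t>0$,
\begin{align}
\PP\{X(f)\ge b+t\}&\le\tfrac12e^{-t^2/(2V)}\quad\text{if }\ \PP\{X(f)\le b\}\ge\tfrac12\,,\label{median}\\
\PP\{X(f)\le\EE X(f)-t\}&\le e^{-t^2/(2V)}\,.\label{mean}
\end{align}
These facts about Gaussian measures can be found in \cite{B} and \cite{L}.

The only input from percolation theory is the following qualitative result \cite[Theorem 1.7]{MRV}.

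\begin{theoremA}
Suppose that $f$ is almost surely $C^3$, that $k(x)\to0$ as $|x|\to\infty$, and that the vector $(f(0),f(x),\nabla f(0),\nabla f(x))$ is non-degenerate for $x\ne0$. Suppose also that the law of $f$ is invariant under the symmetries of the square. Then there is a sequence $R_n\to\infty$ such that, for all $\ell>0$ and $A>0$, the probability that $f\ge\ell$ on some curve crossing $[0,R_n]\times[0,AR_n]$ from left to right tends to $0$.
\end{theoremA}

The non-degeneracy condition holds if the support of $\mu$ contains a circle centered at the origin \cite[Remark 1.2]{MRV}. So Theorem A applies to the fields of Theorem \ref{upper}. A curve from $\Gamma(0,s)$ crosses one of $16$ fixed $\frac s2\times4s$ rectangles in the short direction. Taking $s=2R_n$, we get
\begin{equation}\label{seed}
\liminf_{s\to\infty}\PP\{f\ge\ell\text{ on some }\gamma\in\Gamma(0,s)\}=0\quad\text{for every }\ell>0\,.
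\end{equation}

\section{The idea of the proof}

Take $\delta=1$. As in \cite{FFJNN}, we test the field against a probability measure $\nu$ for which $\int f\,d\nu$ has small variance. By (\ref{decay}), every curve of size $L$ carries such a measure with variance $O(L^{-1/2})$. This proves (\ref{main}) for one fixed curve, but there are far too many curves for a union bound. So we let $\nu$ depend on both the curve and the sample, and then take the worst curve. The resulting random variable still fluctuates only by $O(L^{-1/4})$, and we locate its median by induction on scales. Concentration of similar minimax functionals is used in \cite{MRV}, and the cutting of a path into well separated pieces follows the coarse-graining of \cite{GRS} and \cite{MS}.

The lower bounds come from (\ref{shift}). If $\mu$ charges the unit circle, then $H$ contains a function close to $\cos(\om\cdot x)$ on a rectangle of width $w$ and length of order $w^2$ in the direction $\om$, with squared norm of order $w$. This is Knapp's example from Fourier restriction theory, and we call it a \emph{beam}. One pays for the width of a beam but not for its length, so a horizontal beam of length $L$ costs only $\sqrt L$.

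The difficulty is that the crests of a horizontal beam are vertical. One can travel up and down along them freely, but moving to the right requires bridges over about $L$ troughs. If the harmonics $\cos jx_1$ are available too, we can make the crests very high while keeping the troughs shallow, and the random field then supplies the bridges by itself. This gives the sharpness of Theorem \ref{upper}.

The random plane wave has no harmonics. For it we build the bridges from two more waves, whose directions satisfy $\om_2+\om_3=\om_1=(1,0)$. Each trough needs just one bridge, and \emph{the height of that bridge is ours to choose}. In a strip of width $W$ we line the bridges up along $L/W$ segments of length $W$ in the direction $\om_2$. Then we replace each of these segments by a row of segments of length $v$ in the direction $\om_3$, keeping the projection to the horizontal axis. These are two steps of the Venetian blind construction (see \cite{F}). Now every beam runs lengthwise through the set where it is needed, and the total cost is
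$$
W+\frac LW\,v+\frac Lv\,\sqrt v\,.
$$
For $W=L^{3/4}$ and $v=L^{1/2}$, this is $3L^{3/4}$.

\section{The main lemma}

In this section and the next one we fix a continuous deterministic function $\varphi:\R^2\to\R$ and assume that
\begin{equation}\label{a}
|k(x)|\le|x|^{-a}\quad\text{for some }a>0\,.
\end{equation}
For a curve $\gamma$, let $\mathcal M(\gamma,V)$ be the set of finitely supported probability measures $\nu$ on $\gamma$ with $\EE[(\int f\,d\nu)^2]\le V$. Call a pair $(l,V)$ \emph{admissible} if this set is non-empty for every curve of size at least $l$. For an admissible pair, define
$$
X(z,l,V)=\sup_{\gamma\in\Gamma(z,l)}\ \inf_{\nu\in\mathcal M(\gamma,V)}\int(f+\varphi)\,d\nu\,.
$$
By (\ref{dual}), adding $h\in H$ to $f$ changes $X(z,l,V)$ by at most $\sqrt V\|h\|_H$, so (\ref{median}) applies. We say that $b$ is a \emph{median bound} for $(l,V)$ if $\PP\{X(z,l,V)\le b\}\ge\frac12$ for all $z\in\R^2$.

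\begin{lemma}\label{mainlem}
Let $(l,V)$ be admissible, let $M\in\mathbb N$ and $g>0$, and let
$$
M(l+g)\le l'\le4Ml\,,\qquad V'\ge\frac1M\Bigl(V+2\sum_{n=0}^{M-1}(g+nl)^{-a}\Bigr)\,.
$$
Then $(l',V')$ is admissible, and for every $z$ there is a non-random set $Z$ of at most $(18M)^2$ points such that
\begin{equation}\label{max}
X(z,l',V')\le\max_{z'\in Z}X(z',l,V)\,.
\end{equation}
If $b$ is a median bound for $(l,V)$, then $b+2\sqrt{V\log(18M)}$ is a median bound for $(l',V')$.
\end{lemma}

\begin{proof}
Let $\gamma$ have size at least $l'$. One of its coordinate projections has length at least $M(l+g)$, so $\gamma$ crosses $M$ parallel strips of width $l$ separated by gaps of width $g$. Inside the $j$-th strip, choose an arc $\gamma_j\subset\gamma$ of size exactly $l$. For $j\ne j'$, the distance between $\gamma_j$ and $\gamma_{j'}$ is at least $g+(|j-j'|-1)l$.

Take any $\nu_j\in\mathcal M(\gamma_j,V)$ and put $\nu=\frac1M\sum_j\nu_j$. By (\ref{a}),
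$$
\EE\Bigl[\Bigl(\int f\,d\nu\Bigr)^2\Bigr]\le\frac1{M^2}\Bigl(MV+\sum_{j\ne j'}\bigl(g+(|j-j'|-1)l\bigr)^{-a}\Bigr)\le V'\,.
$$
Thus $\nu\in\mathcal M(\gamma,V')$, and $(l',V')$ is admissible.

If $\gamma\in\Gamma(z,l')$, then every $\gamma_j$ belongs to $\Gamma(z',l)$ for some $z'$ in
$$
Z=l\Z^2\cap Q\bigl(z,(8M+\tfrac12)l\bigr)\,.
$$
This set has at most $(16M+2)^2\le(18M)^2$ points. Taking the infimum over each $\nu_j$ separately, and then the supremum over $\gamma$, we obtain (\ref{max}).

Finally, by (\ref{median}), each $X(z',l,V)$ exceeds $b+2\sqrt{V\log(18M)}$ with probability at most $\frac12(18M)^{-2}$. The last claim follows from (\ref{max}) and the union bound.
\end{proof}

\section{The dyadic iteration and the proof of Theorem \ref{upper}}

Iterating Lemma \ref{mainlem} turns an estimate at one scale into an estimate at all large scales.

\begin{proposition}\label{criterion}
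Let $a\ne1$ and $\eta>0$. There is $\eps=\eps(a,\eta)>0$ with the following property. Suppose that $(\ref{a})$ holds and that, for some $s\ge1$,
\begin{equation}\label{onescale}
\sup_z\PP\{f+\varphi\ge-\eta\text{ on some }\gamma\in\Gamma(z,s)\}\le\eps\,.
\end{equation}
Then, for all sufficiently large $L$,
$$
\sup_z\PP\{f+\varphi\ge0\text{ on some }\gamma\in\Gamma(z,L)\}\le
\begin{cases}
e^{-c_a\eta^2L^a},&a<1\,,\\
e^{-c_a\eta^2L/s},&a>1\,,
\end{cases}
$$
where $c_a>0$ depends only on $a$.
\end{proposition}

\begin{proof}
Let $J$ be a large integer, to be chosen in terms of $a$ and $\eta$, and put $\eps=\frac12(18\cdot2^J)^{-2}$.

\smallskip\noindent\textbf{The first step.}
The pair $(s,1)$ is admissible, and $X(z,s,1)$ is the supremum of $\min_\gamma(f+\varphi)$ over $\gamma\in\Gamma(z,s)$. So $\PP\{X(z,s,1)>-\eta\}\le\eps$. Apply (\ref{max}) with $M=2^J$ and $g=s$. By the union bound, $-\eta$ is a median bound for the pair
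$$
l_J=2^{J+1}s\,,\qquad V_J=2^{-J}\Bigl(1+2\sum_{n=1}^{2^J}n^{-a}\Bigr)\,.
$$

\smallskip\noindent\textbf{The dyadic steps.}
For $j\ge J$, put
$$
l_{j+1}=2(1+j^{-2})\,l_j\,,\qquad V_{j+1}=\tfrac12V_j+2(j^22^{-j})^a\,.
$$
Since $\prod_{j\ge1}(1+j^{-2})<4$, we have $2^js\le l_j\le8\cdot2^js$. Hence Lemma \ref{mainlem} with $M=2$ and $g=l_j/j^2$ takes us from $(l_j,V_j)$ to $(l_{j+1},V_{j+1})$. Summing the identities $2^{j+1}V_{j+1}=2^jV_j+4j^{2a}2^{(1-a)j}$, we get
\begin{equation}\label{Vj}
2^jV_j\le
\begin{cases}
C_a\,j^2\,2^{(1-a)j},&a<1\,,\\
C_a,&a>1\,,
\end{cases}
\end{equation}
with $C_a$ independent of $J$ and $s$. We can therefore choose $J=J(a,\eta)$ so that $\sum_{j\ge J}2\sqrt{V_j\log36}\le\frac\eta4$. Then $-\frac34\eta$ is a median bound for every pair $(l_j,V_j)$.

\smallskip\noindent\textbf{The last step.}
Given a large $L$, choose $j$ with $2^j\le\sqrt L<2^{j+1}$ and put $M=\lfloor L/(2l_j)\rfloor$, so that $2Ml_j\le L\le4Ml_j$. Apply Lemma \ref{mainlem} with $l=g=l_j$, $l'=L$ and
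$$
V'=\frac{V_j}M+\frac{2}{Ml_j^a}\sum_{n=1}^Mn^{-a}\,.
$$
By (\ref{Vj}), $V_j\log(18M)\to0$ as $L\to\infty$. So $-\frac\eta2$ is a median bound for $(L,V')$ when $L$ is large.

The first term of $V'$ is at most $32s\,2^jV_j/L$. If $a<1$, it is $o(L^{-a})$ by (\ref{Vj}), while the second term is at most $\frac2{1-a}(Ml_j)^{-a}\le\frac8{1-a}L^{-a}$. If $a>1$, both terms are at most $C'_as/L$.

If $f+\varphi\ge0$ on some $\gamma\in\Gamma(z,L)$, then $X(z,L,V')\ge0$. By (\ref{median}), this has probability at most $e^{-\eta^2/(8V')}$, which is the required bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{upper}]
By (\ref{decay}), the field $f(\cdot/\delta)$ satisfies (\ref{a}) with $a=\frac12$. Take $\varphi=-\ell$ and $\eta=\frac\ell2$. Condition (\ref{onescale}) holds for some $s\ge1$ by (\ref{seed}) at the level $\frac\ell2$. Scaling back, we obtain
\begin{equation}\label{arm}
\PP\{f\ge\ell\text{ on some }\gamma\in\Gamma(z,L)\}\le e^{-c\ell^2\sqrt{\delta L}}
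\end{equation}
for all $z$ and all large $L$. Every curve crossing $[0,L]^2$ belongs to $\Gamma(0,L)$, so (\ref{main}) follows.
\end{proof}

\begin{remark}\label{general}
The same proof applies to every field covered by Theorem A for which $k(x)=O(|x|^{-a})$, whatever the signs of $k$. For $\ell>0$ it gives $P_\ell(L)\le e^{-cL^a}$ if $a<1$, and $P_\ell(L)\le e^{-cL}$ if $a>1$, with $c=c(f,\ell)>0$. For example, the decay is exponential when $\mu$ is uniform on an annulus of any positive thickness, since then $a=\frac32$.
\end{remark}

\section{Beams and the sharpness of the bound}\label{sharpness}

Fix a smooth even probability density $\rho$ supported on $[-1,1]$ such that $\widehat\rho(y)=\int e^{ity}\rho(t)\,dt$ is non-negative; the convolution square of an even bump will do. Then
$$
0\le\widehat\rho\le1\,,\qquad1-\widehat\rho(y)\le|y|\,,\qquad\widehat\rho(y)=O(1/|y|)\,.
$$
Given a unit vector $\om$, we write $x=x_\parallel\om+x_\perp\om^\perp$.

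\begin{lemma}\label{beam}
Let $f$ be isotropic, let $\om$ be a unit vector, and let $w\ge2$ and $0<\tau\le\frac12$. Suppose that $m_\tau=m([1-\tau,1+\tau])>0$. Then there is a function $u:\R^2\to\mathbb C$ with $|u|\le1$ such that
\begin{align}
|u(x)-\widehat\rho(x_\perp/w)|&\le|x_\parallel|/w^2+\tau|x|\,,\label{near}\\
|u(x)|&\le Cw\,|x_\parallel|^{-1/2}\,,\label{far}\\
|u(x)|&\le C_A(w/|x_\perp|)^A\quad\text{for all }A>0,\text{ if }|x_\perp|>4|x_\parallel|/w\,.\label{off}
\end{align}
Moreover, if $Y\subset\R^2$ is finite and $U(x)=\sum_{y\in Y}u(x-y)$, then
\begin{equation}\label{norm}
\bigl\|\re\bigl(U(x)e^{i\om\cdot x}\bigr)\bigr\|_H^2\le\frac{Cw}{m_\tau}\sum_{y\in Y}|U(y)|\,.
\end{equation}
The constants depend only on $\rho$ and $A$.
\end{lemma}

We call $u(\cdot-y)$ the \emph{beam} with center $y$, direction $\om$, width $w$ and bandwidth $\tau$. Its \emph{axis} is the line $y+\R\om$.

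\begin{proof}
For $|t|\le1$, consider the unit vector $\om(t)=\sqrt{1-t^2/w^2}\,\om+(t/w)\,\om^\perp$. Let $\Lambda$ be the law of $\xi=\lambda\om(t)$, where $t$ has density $\rho$, and $\lambda$ is independent of $t$ and has the law $m$ conditioned on $[1-\tau,1+\tau]$. Put
$$
u(x)=\int e^{i(\xi-\om)\cdot x}\,d\Lambda(\xi)\,.
$$
Clearly $|u|\le1$, and (\ref{near}) follows from the identity
$$
(\xi-\om)\cdot x-tx_\perp/w=(\lambda-1)\,\om(t)\cdot x+\bigl(\sqrt{1-t^2/w^2}-1\bigr)x_\parallel\,.
$$

For fixed $\lambda\in[\frac12,\frac32]$, the integral in $t$ has the phase $\Phi(t)=\lambda\,\om(t)\cdot x$. Since $|\Phi''|\ge|x_\parallel|/(2w^2)$, the van der Corput lemma \cite[Chapter VIII]{S} gives (\ref{far}). If $|x_\perp|>4|x_\parallel|/w$, then $|\Phi'|\ge|x_\perp|/(4w)$ and every derivative of $\Phi$ is $O(|x_\perp|/w)$. Repeated integration by parts then gives (\ref{off}).

The angle between $\om(t)$ and $\om$ has density at most $Cw$. Hence $d\Lambda=G\,d\mu$ with $0\le G\le Cw/m_\tau$. With $T(\xi)=\sum_{y\in Y}e^{-i(\xi-\om)\cdot y}$, we have $U(x)e^{i\om\cdot x}=\int e^{ix\cdot\xi}GT\,d\mu$ and
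$$
\int G^2|T|^2\,d\mu\le\frac{Cw}{m_\tau}\int|T|^2\,d\Lambda=\frac{Cw}{m_\tau}\sum_{y,y'\in Y}u(y-y')\,.
$$
This proves (\ref{norm}).
\end{proof}

We also need to know that a local excursion is very likely to occur in at least one of many places.

\begin{lemma}\label{many}
Suppose that $|k(x)|\le|x|^{-1/2}$. Let $\mathcal C$ be a family of curves lying in a rectangle $[0,t']\times[0,t]$, where $t\ge0$, and put
$$
q=\PP\{f\ge\ell+1\text{ on some }\gamma\in\mathcal C\}\,.
$$
Let $\mathcal C_j$ be the translate of $\mathcal C$ by $(0,j(t+1))$. Then, with probability at least $1-e^{-q^2\sqrt n/10}$, we have $f>\ell$ on some curve from $\mathcal C_0\cup\dots\cup\mathcal C_{n-1}$.
\end{lemma}

\begin{proof}
Put $T_j=\sup_{\gamma\in\mathcal C_j}\min_\gamma f$ and $X=\frac1n\sum_{j=0}^{n-1}\min(1,(T_j-\ell)_+)$. Then $\EE X\ge q$. Given $h\in H$, let $x_j$ maximize $|h|$ on the $j$-th translate of the rectangle. Adding $h$ to $f$ changes $X$ by at most $\frac1n\sum_j|h(x_j)|$. Since $|x_j-x_{j'}|\ge|j-j'|$, inequality (\ref{dual}) bounds the square of this quantity by
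$$
\frac{\|h\|_H^2}n\Bigl(1+2\sum_{j=1}^nj^{-1/2}\Bigr)\le\frac5{\sqrt n}\,\|h\|_H^2\,.
$$
Now (\ref{mean}) gives $\PP\{X=0\}\le e^{-q^2\sqrt n/10}$.
\end{proof}

\begin{theorem}\label{sharp}
Let $f$ be the isotropic field with covariance
$$
k(x)=\sum_{j\ge1}2^{-j}J_0(j|x|)\,.
$$
This field satisfies the assumptions of Theorem \ref{upper} with $\delta=1$. For every $\ell>0$ there is $C=C(\ell)$ such that $P_\ell(L)\ge e^{-C\sqrt L}$ for all large $L$.
\end{theorem}

\begin{proof}
Here $m$ has an atom of mass $2^{-j}$ at every integer $j\ge1$ and no other mass. So $\mu$ has the required gap, and $f$ is smooth because all moments of $\mu$ are finite.

For a large integer $N$, let $p$ be the Fej\'er kernel without its constant term:
$$
p(x)=2\sum_{j=1}^N\Bigl(1-\frac j{N+1}\Bigr)\cos jx_1\,.
$$
Then $p\ge-1$ everywhere, and $p=N$ on the vertical lines $x_1\in2\pi\Z$. Let $\eps=\eps(\frac12,1)$ be given by Proposition \ref{criterion}. We first choose $s$ and $N$ so that
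\begin{equation}\label{dualseed}
\sup_z\PP\{f+p\le\ell+3\text{ on some }\gamma\in\Gamma(z,s)\}\le\eps\,.
\end{equation}

Call the segments $[2\pi n,2\pi(n+1)]\times\{j\}$, $n,j\in\Z$, \emph{rungs}, and call a rung \emph{open} if $f>\ell+4$ on it. A vertical beam of large width and small bandwidth yields a function in $H$ that is positive on $[0,2\pi]\times\{0\}$. Shifting by a large multiple of it and using (\ref{shift}), we see that $f\ge\ell+5$ on a given rung with some probability $q>0$. By Lemma \ref{many}, the probability that none of $s$ given consecutive rungs of one column is open is at most $e^{-q^2\sqrt s/10}$.

Let $s>2\pi$ be an integer. Suppose that $f>\ell+3-N$ on $Q(z,2s)$ and that $f+p\le\ell+3$ on some $\gamma\in\Gamma(z,s)$. Then $\gamma$ meets neither the lines $x_1\in2\pi\Z$ nor the open rungs. So it stays in one column and meets $s$ consecutive rungs, none of which is open. Hence the left hand side of (\ref{dualseed}) is at most
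$$
Cs^2e^{-q^2\sqrt s/10}+\PP\Bigl\{\min_{Q(0,2s)}f\le\ell+3-N\Bigr\}\,.
$$
Choosing first $s$ and then $N$ large, we get (\ref{dualseed}). These choices depend only on $\ell$.

Apply Proposition \ref{criterion} to the field $-f$ with $\varphi=\ell+2-p$ and $\eta=1$, at the scale $\sqrt L$. A curve crossing $\Pi=[0,L]\times[0,\sqrt L]$ from top to bottom contains an arc from one of $O(\sqrt L)$ families $\Gamma(z,\sqrt L)$. So the probability that $f+p\le\ell+2$ on such a curve is $O(\sqrt L\,e^{-cL^{1/4}})$. By planar duality, for large $L$,
\begin{equation}\label{super}
\PP\{f+p\ge\ell+1\text{ on some curve crossing }\Pi\text{ from left to right}\}\ge\tfrac12\,.
\end{equation}

It remains to approximate $p$ on $\Pi$. For $1\le j\le N$, apply Lemma \ref{beam} to the field $f(\cdot/j)$ with $\om=(1,0)$, $w=B\sqrt L$ and $\tau=1/(BL)$. For this field $m_\tau\ge2^{-j}$. Scaling back, we get $h_j\in H$ with
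$$
\|h_j\|_H^2\le C2^jB\sqrt L\,,\qquad|h_j(x)-\cos jx_1|\le Cj/B\quad\text{on }\Pi\,.
$$
For a large $B=B(N)$, the corresponding linear combination $h$ satisfies $|h-p|\le1$ on $\Pi$ and $\|h\|_H^2\le C(\ell)\sqrt L$. By (\ref{super}) and (\ref{shift}), $P_\ell(L)\ge\frac14e^{-C(\ell)\sqrt L}$.
\end{proof}

\section{The random plane wave and the proof of Theorem \ref{rpw}}

Theorem \ref{rpw} is the case $\sigma=0$ of the following statement, combined with Theorem \ref{upper}.

\begin{theorem}\label{blind}
Let $f$ be isotropic, and suppose that for some $\sigma\in[0,\frac12)$ and $c>0$,
$$
m([1-\tau,1+\tau])\ge c\,\tau^\sigma\quad\text{for all small }\tau>0\,.
$$
Then for every $\ell\ge0$ and all large $L$ there is a non-random polygonal line $\gamma$ crossing $[0,L]^2$ from left to right such that
$$
\PP\{f\ge\ell\text{ on }\gamma\}\ge e^{-CL^\beta\log L}\,.
$$
Here $\beta<1$ depends only on $\sigma$, and $\beta=\frac34$ if $\sigma=0$.
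\end{theorem}

\begin{proof}
Put $W=L^{3/4-\sigma/2}$ and $v=W^{(2-\sigma)/3}$. Since $0\le\sigma<\frac12$,
\begin{equation}\label{scales}
L\le W^2\,,\qquad v^{3/2}\le W=o(v^2)\,.
\end{equation}
Let $B\ge2$ be a large constant. Below, the constants in $O(\cdot)$ do not depend on $B$, the length $L$ is large in terms of $B$, and $o(\cdot)$ refers to $L\to\infty$ with $B$ fixed.

\smallskip\noindent\textbf{The beams.}
Take the unit vectors
$$
\om_1=(1,0)\,,\qquad\om_2=\bigl(\tfrac12,\tfrac{\sqrt3}2\bigr)\,,\qquad\om_3=\bigl(\tfrac12,-\tfrac{\sqrt3}2\bigr)\,,
$$
which satisfy $\om_1=\om_2+\om_3$, and the points
$$
y_n=nW\om_1\,,\quad y_{n,j}=y_n+jv\om_2\qquad\bigl(0\le n\le\lceil L/W\rceil,\ |j|\le\lceil W/v\rceil\bigr)\,.
$$
Let $U_1$, $U_2$, $U_3$ be the sums of the following three families of beams:
$$
\begin{array}{c|c|c|c|c}
&\text{centers}&\text{direction}&\text{width}&\text{bandwidth}\\\hline
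U_1&0&\om_1&BW&1/(BL)\\
U_2&y_n&\om_2&Bv&1/(BW)\\
U_3&y_{n,j}&\om_3&B^2\sqrt v&1/(B^3v)
\end{array}
$$
Define
$$
h(x)=\re\bigl(3U_1(x)e^{i\om_1\cdot x}+2U_2(x)e^{i\om_2\cdot x}-2U_3(x)e^{i\om_3\cdot x}\bigr)\,.
$$
All centers lie in the strip $\Sigma=\{|x_2|\le W\}$. On the rectangle $\Pi=[0,L]\times[-W,W]$, we have $U_1=1+O(1/B)$ by (\ref{near}) and (\ref{scales}).

To estimate $U_2$ and $U_3$, fix $x\in\Sigma$. For a beam of the second or third family with center $y$ and width $w$, write $r=|(x-y)_\parallel|$ and $t=|(x-y)_\perp|$. Call the beam \emph{active} if $t\le\max(4r/w,w^{7/6})$. There are $O(L)$ beams, and all widths are at least $L^{1/8}$. So, by (\ref{off}), the inactive beams contribute $o(1)$ in total. Looking at the second coordinate of $x-y$, we get $\frac{\sqrt3}2r\le2W+\frac12t$. Hence every active beam has
$$
r\le3W\,,\qquad t=o(W)\,.
$$

\smallskip\noindent\textbf{The second family.}
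Let $d_n$ be the distance from $x$ to the axis $y_n+\R\om_2$, and put $d=\min_nd_n$. These axes are $\frac{\sqrt3}2W$ apart, so only the beam with the nearest axis can be active. If it is, then (\ref{near}) and (\ref{scales}) give
\begin{equation}\label{U2}
U_2(x)=\widehat\rho\Bigl(\frac d{Bv}\Bigr)+O(1/B)\,.
\end{equation}
If it is not, then $d>(Bv)^{7/6}$, and (\ref{U2}) holds because both $U_2(x)$ and the value of $\widehat\rho$ are $o(1)$.

\smallskip\noindent\textbf{The third family.}
Suppose that the beam centered at $y_{n,j}$ is active. Then $t\le r/\sqrt v+v^{2/3}$. Its center lies on the line $y_n+\R\om_2$, so $|d_n-\frac{\sqrt3}2r|\le\frac12t$. It follows that
\begin{equation}\label{geom}
d_n-v^{2/3}\le r\le2d_n+v^{2/3}\,,\qquad t\le2d_n/\sqrt v+2v^{2/3}\,.
\end{equation}
In particular $d_n\le4W$, which leaves $O(1)$ possible values of $n$. For fixed $n$, the axes of consecutive beams are $\frac{\sqrt3}2v$ apart. By (\ref{geom}), the number of active ones is at most
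$$
1+5\bigl(d_nv^{-3/2}+v^{-1/3}\bigr)\,.
$$

If $d_n>v^{4/3}$, then $r\ge d_n/2$, and by (\ref{far}) each active beam contributes $O(B^2\sqrt{v/d_n})$. Their total contribution is $O(B^2(v^{-1/6}+\sqrt W/v))$, which is $o(1)$ by (\ref{scales}).

The inequality $d_n\le v^{4/3}$ can hold for only one $n$, because $v^{4/3}=o(W)$. For this $n$ we have $d_n=d$, and at most one beam is active. Thus, up to $o(1)$, the sum $U_3(x)$ reduces to at most one term, and $|U_3(x)|\le1+o(1)$.

If $d\le B^2v$, then for this term $r\le3B^2v$ and $|x-y_{n,j}|\le4B^2v$ by (\ref{geom}). So (\ref{near}) shows that the term equals
\begin{equation}\label{U3}
\widehat\rho\Bigl(\frac t{B^2\sqrt v}\Bigr)+O(1/B)\,.
\end{equation}

\smallskip\noindent\textbf{The crests.}
We claim that $|U_2-\overline{U_3}|\le1+O(1/B)$ everywhere on $\Sigma$. If $d>B^2v$, then $U_2=O(1/B)$ by (\ref{U2}), while $|U_3|\le1+o(1)$. If $d\le B^2v$, then both $U_2$ and $U_3$ lie within $O(1/B)$ of the interval $[0,1]$ by (\ref{U2}) and (\ref{U3}). This proves the claim.

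On the vertical lines $x_1\in2\pi\Z$ we have $e^{i\om_1\cdot x}=1$ and $e^{i\om_3\cdot x}=e^{-i\om_2\cdot x}$. Therefore, on the part of these lines lying in $\Pi$,
\begin{equation}\label{crest}
h\ge3\re U_1-2|U_2-\overline{U_3}|\ge1-O(1/B)\,.
\end{equation}

\smallskip\noindent\textbf{The bridges.}
Let $S$ be the union of the segments $y_{n,j}+[-\frac v2,\frac v2]\om_3$. The projection of such a segment to the horizontal axis has length $\frac v2$ and center $nW+\frac{jv}2$. Hence the projection of $S$ covers $[0,L]$.

Let $x$ be within distance $11$ of one of these segments. Then $x\in\Sigma$ and $d\le v$, and the corresponding beam of the third family is active with $t\le11$. By (\ref{U2}) and (\ref{U3}), both $U_2(x)$ and $U_3(x)$ equal $1+O(1/B)$. If in addition $x\in\Pi$ and $\om_2\cdot x\in2\pi\Z$, then $e^{i\om_3\cdot x}=e^{ix_1}$, and
\begin{equation}\label{bridge}
h(x)=2+\cos x_1+O(1/B)\ge1-O(1/B)\,.
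\end{equation}

For each integer $q$ with $0\le2\pi q<L$, take a point of $S$ with first coordinate $2\pi q$. Move vertically by at most $2\pi/\sqrt3$ to reach a line $\om_2\cdot x\in2\pi\Z$. Following this line for the distance $4\pi/\sqrt3$, we arrive at $x_1=2\pi(q+1)$. Since $6\pi/\sqrt3<11$, inequality (\ref{bridge}) holds on the part of this bridge lying in $\Pi$.

Join consecutive bridges by vertical segments and stop at $x_1=L$. The result is a polygonal line $\gamma$ crossing $\Pi$ from left to right. By (\ref{crest}) and (\ref{bridge}), we can fix $B$ so that $h\ge\frac12$ on $\gamma$ for all large $L$.

\smallskip\noindent\textbf{The cost.}
The three families consist of $1$, $O(L/W)$ and $O(L/v)$ beams, and each sum is at most $2$ in absolute value at the centers of its own family. So (\ref{norm}) gives
\begin{align*}
\|h\|_H^2&\le C\Bigl(WL^\sigma+\frac LW\,v\,W^\sigma+\frac Lv\,\sqrt v\,v^\sigma\Bigr)\\
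&=C\bigl(L^{3/4+\sigma/2}+LW^{-(1-2\sigma)/3}+Lv^{-(1-2\sigma)/2}\bigr)\le3CL^\beta
\end{align*}
with some $\beta=\beta(\sigma)<1$. For $\sigma=0$, all three terms equal $L^{3/4}$.

Apply (\ref{median}) to the maximum of $|f|$ on a unit square. By the union bound, $|f|\le C_0\sqrt{\log L}$ on $\Pi$ with probability at least $\frac12$. On this event,
$$
f+2\bigl(\ell+C_0\sqrt{\log L}\bigr)h\ge\ell\quad\text{on }\gamma\,.
$$
Now (\ref{shift}) yields $\PP\{f\ge\ell\text{ on }\gamma\}\ge e^{-C'L^\beta\log L}$. Translating $\gamma$ upwards by $W$ places it in $[0,L]^2$ and completes the proof.
\end{proof}

\begin{remark}\label{threshold}
The restriction on $\sigma$ cannot be relaxed beyond $\frac12$. For $\sigma>0$, take $dm(\lambda)=2\sigma\lambda(1-\lambda^2)^{\sigma-1}\,d\lambda$ on $[0,1]$. By Sonine's formula,
$$
k(x)=C_\sigma|x|^{-\sigma}J_\sigma(|x|)=O(|x|^{-\sigma-1/2})\,,
$$
and $m([1-\tau,1])\ge\tau^\sigma$. The random plane wave is the limiting case $\sigma=0$. Let $\ell>0$. By Remark \ref{general}, $P_\ell(L)$ decays exponentially if $\sigma>\frac12$. By the same remark and Theorem \ref{blind}, it lies between two stretched exponentials if $\sigma<\frac12$. We leave the case $\sigma=\frac12$ open.
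\end{remark}

We finish with the size of the largest excursion. Fix $\ell>0$, and let $D(R)$ be the supremum of the sizes of the curves in $[0,R]^2$ on which $f\ge\ell$. Answering a question of Sodin, \cite[Corollary 1.10]{MRV} showed that $D(R)/R\to0$ in probability for the random plane wave.

\begin{corollary}\label{largest}
There are constants $c,C>0$, depending on $f$ and $\ell$, such that the following hold with probability tending to $1$ as $R\to\infty$.
\begin{enumerate}
\item[(i)] For every field of Theorem \ref{upper}, $D(R)\le C\log^2R$.
\item[(ii)] For the field of Theorem \ref{sharp}, $D(R)\ge c\log^2R$.
\item[(iii)] For the random plane wave, $D(R)\ge c\,(\log R/\log\log R)^{4/3}$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (i), apply (\ref{arm}) with $L=C\log^2R$ and sum over the $O(R^2)$ relevant points $z\in L\Z^2$. For (ii) and (iii), let $L$ be the claimed lower bound. If $c$ is small, then $P_{\ell+1}(L)\ge R^{-1/10}$ by Theorem \ref{sharp} or Theorem \ref{rpw} respectively. Apply Lemma \ref{many} to the family of curves crossing $[0,L]^2$ from left to right, with $n=\lfloor R/(L+1)\rfloor$. Since $R^{-1/5}\sqrt n\to\infty$, the claim follows.
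\end{proof}

\end{document}
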